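\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\lambda}
\newcommand{\bx}{\mathbf x}
\newcommand{\be}{\mathbf e}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\title[The Onsager exponent for the magnetic energy]{Sharpness of the Onsager exponent $2/3$ for the magnetic energy in Hall and electron MHD}
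\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the ideal Hall magnetohydrodynamics (MHD) system and the ideal electron MHD equation on $\T^3$. The magnetic energy balance is known to hold when the magnetic field $B$ has more than $\frac23$ of a derivative in $L^3$. We construct a continuous weak solution of the unforced Hall MHD system which has $B\in C_tB^s_{3,\infty}$ for every $s<\frac23$ and violates this balance: magnetic energy disappears on a plane at a constant rate. For electron MHD, and for Hall MHD with a $C^1$ velocity, we obtain the same conclusion in the presence of a $C^\infty$ force.

\bigskip

CLASSIFICATION CODE: 35Q35, 35D30, 76B03, 76W05.
\end{abstract}

\maketitle

\section{Introduction}

Consider the ideal Hall magnetohydrodynamics (MHD) system on $\T^3=(\R/2\pi\mathbb Z)^3$,
\begin{align}
u_t+\div(u\otimes u-B\otimes B)+\nabla p&=G,\label{mom}\\
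B_t+\curl((J-u)\times B)&=0,\label{ind}
\end{align}
where $\div u=\div B=0$ and $J=\curl B$. Here $u$ is the ion velocity, $B$ is the magnetic field and $G$ is a body force. At small scales the motion of the ions is negligible, and one is left with the electron MHD equation
\begin{equation}\label{emhd}
B_t+\curl(J\times B)=F,
\end{equation}
in which we also allow a force. The physical background can be found in \cite{KCY}.

Our subject is the regularity that a weak solution needs in order to obey the balance of magnetic energy. We work in a class where every term of that balance is defined.

\begin{defn}
A pair $(u,B)$ of bounded divergence-free fields on $\T^3\times[0,T]$ with $J\in L^1_{t,x}$ is a weak solution of \eqref{mom}--\eqref{ind} if these equations hold in the sense of distributions for some $p$. Weak solutions of \eqref{emhd} are defined in the same way.
\end{defn}

For such fields $J\times B=\div(B\otimes B)-\frac12\nabla|B|^2$, so they are also weak solutions in the usual $L^2$ sense. Given a solution of \eqref{ind} in this class, we define the magnetic energy defect $\mathcal D$ by
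\begin{equation}\label{defect}
\partial_t\tfrac12|B|^2+\div\big(((J-u)\times B)\times B\big)+u\cdot(J\times B)=-\mathcal D .
\end{equation}
Poynting's theorem states that $\mathcal D=0$ for smooth solutions.

The Hall term carries energy through the frequency $\la$ at a rate of order $\la^2\|B_\la\|_{L^3}^3$, where $B_\la$ is the part of $B$ near that frequency. The Onsager exponent for the magnetic energy should therefore be $\frac23$. The positive half of this prediction goes back to Dumas and Sueur \cite{DS}: if $B\in L^3_tB^s_{3,\infty}$ with $s>\frac23$, then $\mathcal D=0$ (see Lemma \ref{le-cons}). This paper is about the negative half.

\subsection{Main results}\label{sec-results}

Set
\[
\mathcal X=\bigcap_{\beta<1/3}C_tC^\beta_x\ \cap\bigcap_{1\le p<3/2}C_tW^{1,p}_x .
\]
Applying $\|\cdot\|_{L^3}^3\le\|\cdot\|_{L^\infty}^{3-p}\|\cdot\|_{L^p}^p$ to increments, we see that
\[
\mathcal X\subset C_tB^s_{3,\infty}\qquad\text{for every } s<\tfrac23 .
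\]
We write $\bx=(x_1,x_2,x_3)$ and denote by $\delta(x_2)$ the surface measure on the plane $\{x_2=0\}$.

\begin{thm}\label{thm-main}
For every $T>0$ there is a weak solution of \eqref{mom}--\eqref{ind} with $G=0$ such that
\[
u\in C(\T^3\times[0,T]),\qquad B\in\mathcal X,\qquad \mathcal D=\delta(x_2).
\]
The kinetic energy obeys its usual balance $\frac{d}{dt}\frac12\int|u|^2=\int u\cdot(J\times B)$, and
\[
\frac{d}{dt}\,\frac12\int_{\T^3}\big(|u|^2+|B|^2\big)\,d\bx=-4\pi^2 .
\]
\end{thm}

Together with Lemma \ref{le-cons}, this determines the threshold.

\begin{cor}
For weak solutions of the unforced Hall MHD system, the condition $B\in L^3_tB^s_{3,\infty}$ implies the magnetic energy balance if $s>\frac23$. It does not imply this balance, even in integrated form, if $s<\frac23$.
\end{cor}

The defect is not caused by the roughness of $u$. If a smooth force is allowed, the velocity can be taken regular or removed altogether.

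\begin{thm}\label{thm-2}
The following hold, with solutions that are $2\pi$-periodic in time and smooth outside $\{x_2=0\}$.
\begin{itemize}
\item[(i)] There are a divergence-free $F\in C^\infty(\T^3\times\R)$ and a weak solution $B\in\mathcal X$ of \eqref{emhd} such that
\[
\frac{d}{dt}\,\frac12\int_{\T^3}|B|^2\,d\bx=\int_{\T^3}F\cdot B\,d\bx-4\pi^2 .
\]
\item[(ii)] There are $G\in C^\infty(\T^3\times\R)$ and a weak solution of \eqref{mom}--\eqref{ind} with $u\in C_tC^1_x$, $B\in\mathcal X$ and $\mathcal D=\delta(x_2)$ such that
\[
\frac{d}{dt}\,\frac12\int_{\T^3}\big(|u|^2+|B|^2\big)\,d\bx=\int_{\T^3}G\cdot u\,d\bx-4\pi^2 .
\]
\end{itemize}
\end{thm}

\begin{rem}
A smooth force plays no role in the commutator proofs of the energy balance. Theorem \ref{thm-2} thus shows that the exponent $\frac23$ is sharp for the total energy of both smoothly forced models. We do not know how to take $F=0$ in (i), or $G=0$ in (ii) while keeping $u$ above the regularity $\frac13$. These questions remain open, as does the analogue of our results with $C^s$ in place of $B^s_{3,\infty}$.
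\end{rem}

\subsection{Relevant previous work}

The exponents $\frac23$ for the energy and $\frac13$ for the magnetic helicity were identified in \cite{DS}, following the method of Constantin, E and Titi \cite{CET}. The criteria were extended to electron MHD and refined by Dai, Krol and Liu \cite{DKL} and by Wang, Yang and Ye \cite{WYY}. In the opposite direction, Dai and Liu \cite{DL} constructed non-conservative solutions of electron MHD in $C_tH^\alpha$ for a small $\alpha>0$, and continuous solutions are constructed in the preprint \cite{Sil}. For convex integration in the resistive Hall MHD system see \cite{Dai21,PW}. For axisymmetric toroidal fields, electron MHD reduces to the Burgers equation \cite{KCY,CW}, whose shocks dissipate energy at the regularity $B^{1/3}_{3,\infty}$. To our knowledge, no solution with a magnetic energy defect was known in $L^3_tB^s_{3,\infty}$ for any $s>\frac13$, with or without a smooth force.

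The scheme of Dai \cite{Dai24} brings the temporal oscillations of Cheskidov and Luo \cite{ChL} to electron MHD. In that scheme one perturbs the magnetic potential and tunes the temporal frequency $\tau=\la^n$ independently of the spatial frequency $\la$. Our construction has two steps. First we build a cascade of waves in the potential along which $\tau\approx\la^{5/3}$. Then we remove the force by convex integration with temporal pulses and a temporal corrector, adapted from that scheme. The pulses have disjoint supports, as in Giri and Radu \cite{GR}.

Several other ingredients are borrowed. Coupling two frequencies by a periodic modulation of the medium is the quasi-phase matching of nonlinear optics \cite{ABDP}. The amplitude equations are derived by Whitham's averaged Lagrangian method \cite{Wh}. Localized plane waves and subsolutions are due to De Lellis and Sz\'ekelyhidi \cite{DLS}. Volume-preserving diffeomorphisms were used to keep the induction equation of ideal MHD exact by Enciso, Pe\~nafiel-Tom\'as and Peralta-Salas \cite{EPP}, and by Giardi and Sz\'ekelyhidi \cite{GS1,GS2}, who generate them as time-one flows.

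Section \ref{sec-prop} states two iteration propositions, and Section \ref{sec-proof} derives the theorems from them. The propositions are proved in Sections \ref{sec-I} and \ref{sec-II}.

\section{The main inductive propositions and heuristic analysis}\label{sec-prop}

\subsection{The relaxed systems}

The cascade is independent of $x_3$. We describe it in coordinates in which the level curves of the magnetic potential are straight.

A \emph{triple} $(\vp,\chi,h)$ consists of a function $h=f(y)^2$, with $f$ smooth, and two smooth functions $\vp,\chi$ of $(x,y,t)$. We require $\vp,\chi$ to be $2\pi$-periodic in $x$ and $t$ and odd in $x$, with $|\vp_{xy}|\le\frac12$. Put
\[
\xi=\vp_x,\qquad Y=1+\xi_y,\qquad x_1=x,\qquad x_2=y+\xi(x,y,t).
\]
The derivatives with respect to the physical variables $(x_1,x_2,t)$ are
\[
D_1=\partial_x-\frac{\xi_x}{Y}\partial_y,\qquad D_2=\frac1Y\partial_y,\qquad D_t=\partial_t-\frac{\xi_t}{Y}\partial_y .
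\]
We write $\Delta=D_1^2+D_2^2$ and $\{a,b\}=D_1aD_2b-D_2aD_1b=(a_xb_y-a_yb_x)/Y$.

Let $\mu\ge0$. The value $\mu=0$ will give electron MHD and $\mu=1$ will give Hall MHD; other values arise by rescaling. Let $\psi=\psi(y)$ satisfy $\psi'=f$, and let $v$ be a further function. We define
\begin{equation}\label{fields}
b=\vp_t-\mu\chi,\qquad B=(D_2\psi,-D_1\psi,b),\qquad u=(-\mu D_2\chi,\ \mu D_1\chi,\ v-\mu\psi).
\end{equation}
Then $J-u=(D_2\vp_t,-D_1\vp_t,\mu\psi-\Delta\psi-v)$. The first two components of \eqref{ind} follow from
\begin{equation}\label{psi}
D_t\psi+\{\vp_t,\psi\}=0,
\end{equation}
which holds identically. The third component is $D_tb+\{\vp_t,b\}+\{\psi,\Delta\psi\}=\{v,\psi\}$. A direct computation gives
\[
f\Delta\psi=\partial_yP-\partial_x\Big(\frac{h\xi_x}{Y}\Big),\qquad P:=\frac{h(1+\xi_x^2)}{2Y^2}=\frac{B_1^2+B_2^2}2 .
\]
Hence \eqref{ind} holds as soon as $fv_x=E_1$, where the two errors of a triple are
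\begin{equation}\label{errors}
E_1=Yb_t-\vp_{yt}b_x+\partial_x^2\Big(\frac{h\xi_x}Y\Big)-\partial_x\partial_yP,\qquad E_2=\Delta\chi+b .
\end{equation}
Both are odd in $x$. The second error measures the canonical vorticity of the ions: for $\mu=1$,
\begin{equation}\label{Omega}
\Omega:=\curl u+B=(D_2v,-D_1v,E_2).
\end{equation}

Let $\av{\cdot}$ denote the average over $x$ and $t$. The energy flux toward decreasing $y$ is
\[
\Pi(y)=-\av{\xi_tP}+\mu\av{\tfrac12\xi_t\big(\mu\chi^2+(D_1\chi)^2+(D_2\chi)^2\big)+\chi(D_2-\xi_xD_1)D_t\chi}.
\]
By Lemma \ref{le-flux},
\begin{equation}\label{flux}
\Pi'=-\av{\vp_tE_1}+\mu\av{Y\chi D_tE_2}.
\end{equation}
For positive integers $\la,\tau$ we define the rescaled triple
\[
\mathcal S_{\la,\tau}(\vp,\chi,h)=\big(\la^{-2}\vp,\ \tau\la^{-4}\chi,\ \tau^2\la^{-4}h\big)(\la x,\la y,\tau t).
\]
Its errors and flux for the parameter $\mu$ are obtained from those of $(\vp,\chi,h)$ for the parameter $\mu\la^{-2}$ by
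\begin{equation}\label{scaling}
(E_1,E_2,\Pi)\longmapsto\big(\tau^2\la^{-2}E_1,\ \tau\la^{-2}E_2,\ \tau^3\la^{-5}\Pi\big)(\la x,\la y,\tau t).
\end{equation}

The second relaxed system is used to remove the force. Fix $a\in(0,\pi)$ and let $\mathcal U=\{0<x_2<a\}\subset\T^3$. A \emph{subsolution} $(u,B,R)$ is a continuous weak solution on $\T^3\times[0,T]$ of \eqref{ind} and
\begin{equation}\label{sub}
u_t+\div(u\otimes u-B\otimes B+R)+\nabla p=0
\end{equation}
with the following properties. The tensor $R$ is symmetric and vanishes outside $\mathcal U$. In $\mathcal U\times[0,T]$ all three fields are smooth, $R$ is positive definite, and $B_1>0$.

\subsection{Iteration statements}

A function is $O(\ve^k)$ if each of its $C^j$ norms is at most $C_j\ve^k$, with $C_j$ independent of $\ve$ and $\mu$. It is $O(\ve^\infty)$ if it is $O(\ve^k)$ for every $k$. We write $\|\cdot\|_0$ for the supremum norm.

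\begin{prop}[Frequency conversion]\label{prop-1}
There is $h_*>0$ with the following property. For small $\ve>0$ and $0\le\mu\le\ve^3$ there is a triple $\mathcal W_{\ve,\mu}$, defined for $y\in\R$, with $h=h_*$, $\Pi=\ve^2$ and
\begin{equation}\label{bounds}
(\vp,\chi)=O(\ve),\qquad h=O(1),\qquad h\ge h_*/5,\qquad (E_1,E_2)=O(\ve^\infty).
\end{equation}
Moreover, let $(m,n)\in\{(2,2),(1,3)\}$, $\mu\le\ve^4$ and $\ve'=\ve(m^5/n^3)^{1/2}$. Then there are $L\in[1,\ve^{-3}]$ and a triple on $0\le y\le L$ which satisfies \eqref{bounds} and equals
\[
\mathcal S_{m,n}\mathcal W_{\ve',\mu/m^2}\ \text{ near } y=0,\qquad \mathcal W_{\ve,\mu}(x,y-L,t)\ \text{ near }y=L .
\]
\end{prop}

\begin{prop}[Reduction of the stress]\label{prop-2}
There is an absolute constant $M$ with the following property. Given a subsolution $(u,B,R)$ and $\delta>0$, there is a subsolution $(\tilde u,\tilde B,\tilde R)$, equal to $(u,B,R)$ outside a compact subset of $\mathcal U$, such that
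\begin{gather}
\|\tilde R\|_0\le\delta,\qquad \|\tilde u-u\|_0+\|\tilde B-B\|_0+\|\tilde J-J\|_0\le M\|R\|_0^{1/2},\label{iter-1}\\
\int_{\T^3}\big(|\tilde u|^2+|\tilde B|^2+\tr\tilde R\big)\,d\bx=\int_{\T^3}\big(|u|^2+|B|^2+\tr R\big)\,d\bx\quad\text{for all }t.\label{iter-2}
\end{gather}
\end{prop}

\subsection{Heuristics}

Above the regularity $\frac13$ the magnetic helicity is conserved, so one cannot expect to cancel an arbitrary stress in the induction equation. We use true waves instead.

A whistler wave with spatial frequency $\la$ and temporal frequency $\tau$ lives in a field of size $\tau\la^{-2}$. If its relative amplitude is $\ve$, it carries the energy flux $\ve^2\tau^3\la^{-5}$. We ask for unit flux and let $\ve$ tend to zero more slowly than any power of $\la$. This forces
\[
\tau\approx\la^{5/3},\qquad |B|\approx\la^{-1/3}.
\]
If the wave occupies a layer of thickness about $\la^{-1}$, the field there has $L^3$ norm about $\la^{-2/3}$, which is the critical size.

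It remains to pass the whole flux from one layer to the next. Every shear field $(f(y),0,0)$ is a steady state, so $f$ is at our disposal. Small ripples in $f$ convert a wave $(\la,\tau)$ into $(2\la,2\tau)$ or into $(\la,3\tau)$, up to an error $O(\ve^\infty)$. A suitable mixture of the two conversions follows the curve $\tau\approx\la^{5/3}$, and the errors add up to a smooth force.

In Hall MHD this force can be moved to the momentum equation and then removed. Indeed, a displacement of the field lines with frequency $\la$ and size $\la^{-2}$ changes $B$ only by $O(\la^{-1})$. It changes $J$, and with it $u$, by $O(1)$. We can thus produce Reynolds stresses without affecting the regularity of $B$ or its defect.

\section{Proof of main results}\label{sec-proof}

\subsection{Proof of Theorem \ref{thm-2}}\label{sec-cascade}

Let $\mu\in\{0,1\}$.

\emph{Frequencies.} For each integer $k\ge1$ choose $\ve^{(k)}\le1/k$ such that the errors in Proposition \ref{prop-1} have $C^k$ norm at most $(\ve/4)^{k^2}$ when $\ve\le\ve^{(k)}$. Let the positive integers $k_j$ be nondecreasing and tend to infinity so slowly that $4\cdot2^{-j/k_j}\le\ve^{(k_j)}$ for large $j$. Put
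\[
\bar\ve(2^j)=2^{-(1/k_1+\dots+1/k_j)}\le2^{-j/k_j}.
\]
Starting from $\la_0=\tau_0=1$, define $\ve_q=(\la_q^5/\tau_q^3)^{1/2}$ and
\[
(\la_{q+1},\tau_{q+1})=
\begin{cases}
(2\la_q,2\tau_q)&\text{if }\ve_q\le\bar\ve(\la_q),\\
(\la_q,3\tau_q)&\text{otherwise.}
\end{cases}
\]
The first alternative multiplies $\ve_q/\bar\ve(\la_q)$ by a number in $[2,4]$. The second divides it by $\sqrt{27}$. The ratio therefore stays in $[\frac16,4]$, and the second alternative never occurs twice in a row. Thus
\[
\la_{q+2}\ge2\la_q,\qquad \ve_q\to0,\qquad \ve_q=\la_q^{-o(1)},\qquad \tau_q=\la_q^{5/3+o(1)}.
\]
For $q\ge q_0$, with $q_0$ large, we apply Proposition \ref{prop-1} with $\ve_q$, with $\mu_q=\mu\la_q^{-2}\le\ve_q^4$, and with $(m,n)=(\la_{q+1}/\la_q,\tau_{q+1}/\tau_q)$. We obtain a triple on $[0,L_q]$. If $\la_q=2^j$, its errors are at most $\la_q^{-k_j}$ in $C^{k_j}$.

\emph{The fields.} Let $y_q=\sum_{i\ge q}L_i/\la_i=\la_q^{-1+o(1)}$. Rescale the $q$-th triple by $\mathcal S_{\la_q,\tau_q}$ and translate it to the layer $y_{q+1}\le y\le y_q$. Consecutive pieces agree near their common boundary.

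Above $y_{q_0}$ we continue the rescaled wave $\mathcal W_{\ve_{q_0},\mu_{q_0}}$, and we cut off $\vp$ and $\chi$ smoothly before $y$ reaches $a:=y_{q_0}+\la_{q_0}^{-1}<\pi$. On $(0,a]$ we take $f=\sqrt h$. We extend $f$ smoothly to $(0,\pi]$ so that it vanishes near $\pi$ and has zero integral, and we set $\psi=\int_0^yf$. Since $E_1$ is odd in $x$, we can define $v$ for $0<y<a$ by
\[
fv_x=E_1,\qquad \int_\T Yv\,dx=0 .
\]
We put $v=0$ for $y\ge a$, and extend all functions by zero to $-\pi\le y\le0$. Then \eqref{fields} defines $u$ and $B$ on $\T^3\times\R$. They are smooth and solve \eqref{ind} outside $\{x_2=0\}$.

In the $q$-th layer $x_2$ is comparable to $y=\la_q^{-1+o(1)}$, and
\[
|B|+|\nabla u|+\la_q^{-1}|\nabla B|\lesssim\tau_q\la_q^{-2}=\la_q^{-1/3+o(1)},\qquad |D_tu|\lesssim\la_q^{1/3+o(1)}.
\]
Hence $|B|+x_2|\nabla B|\lesssim_\beta x_2^\beta$ for every $\beta<\frac13$. It follows that $B\in\mathcal X$ and $u\in C_tC^1_x$, and that $D_tu$ and $J\times B$ belong to $L^\infty_tL^2_x$.

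Each further derivative costs at most a fixed power of $\la_q$, whereas the errors and their derivatives decay faster than every power. Consequently $v$ and $E_2$, as well as their products with $u$ and $B$, are smooth on $\T^3\times\R$ and vanish to infinite order on $\{x_2=0\}$. The same is true for products of their derivatives with $u$ and $B$.

\emph{The induction equation across the plane.} Write $V=J-u$. Both terms of \eqref{psi} are integrable, and the time derivative is tangent to the plane. So \eqref{psi} holds in distributions, and so do the first two components of \eqref{ind}. The weak form of the third component is
\[
\iint\big(b\,(D_t\zeta-V\cdot\nabla\zeta)+V_3\,B\cdot\nabla\zeta\big)\,d\bx\,dt=0 .
\]
It holds with $\zeta\eta(y)$ in place of $\zeta$, whenever $\eta$ vanishes near $y=0$. Both $D_t-V\cdot\nabla$ and $B\cdot\nabla$ annihilate functions of $y$, so no derivative falls on $\eta$. We let $\eta\to1$ and conclude by dominated convergence.

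\emph{The defect.} The moving surface $\{y=y_q\}$ has the normal $\mathbf n=(-\xi_x,1,0)$, with $B\cdot\mathbf n=0$ and $V\cdot\mathbf n=-\xi_t$. Hence $((V\times B)\times B)\cdot\mathbf n=\xi_t|B|^2$. We integrate Poynting's theorem against a test function over $\{y>y_q\}$. The motion of the surface contributes $-\frac12\xi_t|B|^2$ to the flux, and we obtain
\[
\mathcal D(\zeta)=-\lim_{q\to\infty}\int_{\{y=y_q\}}\zeta\,\tfrac12\xi_t|B|^2\,dx\,dx_3\,dt .
\]
On this surface $\frac12\xi_t|B|^2$ is bounded by $C\ve_q^{-1}=\la_q^{o(1)}$, and it has the periods $2\pi/\la_q$ in $x$ and $2\pi/\tau_q$ in $t$. Since $\xi_t=b_x+\mu\chi_x$, its average is $\av{\xi_tP}+\frac\mu2\av{\chi_xb^2}$. By \eqref{scaling} this equals
\[
\tau_q^3\la_q^{-5}\big(-\ve_q^2+O(\mu_q\ve_q^2)\big)=-1+O(\mu_q).
\]
The surface lies within $\la_q^{-1+o(1)}$ of the plane. Therefore $\mathcal D=\delta(x_2)$.

\emph{Proof of (i).} For $\mu=0$ we have $u=v\be_3$. Then \eqref{ind} is \eqref{emhd} with the smooth force $F=\curl(u\times B)$, and $\int F\cdot B=-\int u\cdot(J\times B)$. Integrating \eqref{defect} over $\T^3$ proves (i).

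\emph{Proof of (ii).} For $\mu=1$ let $G$ be the Leray projection of $u_t+\div(u\otimes u-B\otimes B)$. The mean of $u$ is constant in time by the normalization of $v$, so $G$ has zero mean. By \eqref{ind} and \eqref{Omega},
\[
\curl G=\Omega_t+\curl(\Omega\times u),
\]
which is smooth on $\T^3\times\R$. Hence $G$ is smooth. The regularity of $u$ allows us to test \eqref{mom} with $u$. Adding the integral of \eqref{defect} proves (ii). \qed

\subsection{Proof of Theorem \ref{thm-main}}

Denote by $(u^0,B^0)$ the solution just constructed for $\mu=1$. In $\mathcal U$ its first magnetic component is $f/Y>0$.

Outside $\overline{\mathcal U}$ both fields are steady shears, so $G=\nabla p$ there, with $p$ smooth up to the boundary. We subtract from $G$ the gradient of a smooth extension of $p$. Now $G$ is smooth, has zero mean and vanishes outside $\mathcal U$. In particular it vanishes to infinite order on $\{x_2=0\}$. By Theorem \ref{thm-2}(ii), the total energy of $(u^0,B^0)$ is then a smooth function of time.

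Let $\mathcal R$ be the operator of Lemma \ref{le-div}. Define
\[
R^0=-\mathcal RG+c(t)\,x_2(a-x_2)\,\Id\quad\text{in }\mathcal U,\qquad R^0=0\quad\text{elsewhere},
\]
where the smooth function $c$ is determined by
\begin{equation}\label{energy}
\int_{\T^3}\big(|u^0|^2+|B^0|^2+\tr R^0\big)\,d\bx=e_0-8\pi^2t .
\end{equation}
If the constant $e_0$ is large, $R^0$ is positive definite in $\mathcal U\times[0,T]$, and $(u^0,B^0,R^0)$ is a subsolution.

Repeated use of Proposition \ref{prop-2} gives subsolutions $(u^q,B^q,R^q)$ with $\|R^q\|_0\le4^{-q}$ for $q\ge1$. By \eqref{iter-1}, the sequences $u^q$, $B^q$ and $J^q-J^0$ converge uniformly. The limit $(u,B)$ is a continuous weak solution with $G=0$. The field $B-B^0$ is divergence-free and has a continuous curl, so it belongs to $C_tW^{1,p}_x$ for all $p<\infty$. Hence $B\in\mathcal X$.

Each $(u^q,B^q)$ is a smooth solution of \eqref{ind} in $\mathcal U$ and equals $(u^0,B^0)$ outside a compact subset of $\mathcal U$. Its defect is therefore $\delta(x_2)$. Every term on the left of \eqref{defect} converges, so the limit has the same defect. Finally, \eqref{iter-2} and \eqref{energy} give $\int(|u|^2+|B|^2)=e_0-8\pi^2t$. Comparing this with the integral of \eqref{defect} yields the kinetic energy balance. \qed

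\section{Proof of the iteration proposition I: frequency conversion}\label{sec-I}

\subsection{Building blocks}

We use three standing waves, with frequencies in $x$ and $t$ given by
\[
(m_1,n_1)=(1,1),\qquad(m_2,n_2)=(2,2),\qquad(m_3,n_3)=(1,3).
\]
For $0<h_0<\frac14$ set
\[
\kappa_i=\Big(\frac{n_i^2}{m_i^2h_0}-m_i^2\Big)^{1/2},\qquad w_i(x)=\frac{2\sin(m_ix)}{m_i\sqrt{h_0\kappa_i}} .
\]
We treat the phases $\theta=(\theta_1,\theta_2,\theta_3)\in\T^3$ as independent variables and put $\partial_t=\sum n_i\partial_{\theta_i}$ and $\partial_y^0=\sum\kappa_i\partial_{\theta_i}$. The linear part of $E_1$ is
\[
\mathcal L=\partial_t^2+h_0\partial_x^2\big(\partial_x^2+(\partial_y^0)^2\big).
\]
It multiplies $\sin(mx)e^{il\cdot\theta}$, where $m\ge1$ and $l\in\mathbb Z^3$, by the symbol
\[
-\Big(\sum l_in_i\Big)^2+h_0m^2\Big(\Big(\sum l_i\kappa_i\Big)^2+m^2\Big).
\]

\begin{lem}\label{le-symbol}
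{\rm(i)} If $l_2=l_3=0$ and $(m,l_1)\ne(1,\pm1)$, the symbol has modulus at least $h_0$.

{\rm(ii)} If $h_0$ is transcendental, the symbol vanishes exactly when $(m,l)=(m_i,\pm\be_i)$ for some $i$.
\end{lem}

\begin{proof}
In case (i) the symbol is $(m^2(1-h_0)-1)l_1^2+h_0m^4$. This equals $h_0(1-l_1^2)$ for $m=1$, and it is at least $16h_0$ for $m\ge2$.

For (ii) let $z=1/h_0$. The squares $\kappa_i^2$ are $z-1$, $z-4$ and $9z-1$, which are distinct primes of $\mathbb Q[z]$. Hence $1,\kappa_1\kappa_2,\kappa_1\kappa_3,\kappa_2\kappa_3$ are linearly independent over $\mathbb Q(z)$. If the symbol vanishes, then $(\sum l_i\kappa_i)^2\in\mathbb Q(z)$, so $l=k\be_i$ for some $i$ and
\[
k^2n_i^2z=m^2\big(k^2n_i^2m_i^{-2}z-k^2m_i^2+m^2\big).
\]
Comparing coefficients gives $m=|k|m_i$, and then $m=m_i$ and $|k|=1$. The converse is the definition of $\kappa_i$.
\end{proof}

We fix a transcendental $h_*\in(0,\frac1{36})$, small enough for Lemma \ref{le-amp} below to apply. The amplitudes of the waves are denoted by $\ve\rho_i$, and we write
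\[
\rho_1=r(1-\nu),\qquad\rho_2=r\nu,\qquad\sigma=\ve^2y .
\]
Two kinds of medium are used.

\begin{itemize}
\item[(C)] \emph{Converter.} Here $h_0\in\{h_*/4,9h_*\}$ is constant and $h=h_0+\ve h_1$, where
\[
h_1=\re\big(z_2A_2e^{i\ell_2\cdot\theta}+z_3A_3e^{i\ell_3\cdot\theta}\big),\qquad A_2=\gamma_2(\sigma)\rho_2,\quad A_3=\gamma_3(\sigma)\nu(1-\nu)\rho_3,
\]
with $\ell_2=(-2,1,0)$ and $\ell_3=(-1,-1,1)$. The constants $z_j\in\mathbb C$ and the cutoff functions $\gamma_j$ are chosen later. Note that $\partial_th=0$.
\item[(T)] \emph{Taper.} Here $h=h_0(\sigma)\in[h_*/4,9h_*]$ varies slowly. Only the first wave is present: $\nu=\rho_3=0$, and nothing depends on $\theta_2$ or $\theta_3$.
\end{itemize}
The functions $h_0,\gamma_2,\gamma_3$ of $\sigma$ will be bounded, with all their derivatives, uniformly in $\ve$.

\subsection{Perturbations to all orders}

We shall substitute $\theta_i=n_it+\vartheta_i(y)$ and $\rho_i=\rho_i(y)$, where
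\begin{equation}\label{ode}
\vartheta_i'=\kappa_i+\ve^2K_i,\qquad\rho_i'=\ve^2\Gamma_i\rho_i,
\end{equation}
and $K_i,\Gamma_i$ are real functions of $(r,\nu,\rho_3,\sigma)$. By the chain rule, $\partial_y$ becomes
\begin{equation}\label{dy}
\partial_y=\partial_y^0+\ve^2\Big(\partial_\sigma+\sum_i\big(K_i\partial_{\theta_i}+\Gamma_i\rho_i\partial_{\rho_i}\big)\Big).
\end{equation}
In the variables $(r,\nu)$ we have
\begin{equation}\label{euler}
\rho_1\partial_{\rho_1}=(1-\nu)\,r\partial_r-\nu(1-\nu)\partial_\nu,\qquad
\rho_2\partial_{\rho_2}=\nu\,r\partial_r+\nu(1-\nu)\partial_\nu .
\end{equation}
We write $\mu=\ve^3\mu'$ and regard $\mu'\in[0,1]$ as a parameter. Let $\mathcal P$ be the algebra of real functions that are trigonometric polynomials in $(x,\theta)$ and polynomials in $(r,\nu,\rho_3,\mu')$. Their coefficients are functions of $\sigma$, uniformly bounded with all derivatives.

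\begin{lem}\label{le-formal}
In both cases there are formal series with coefficients in $\mathcal P$,
\[
\vp=\sum_{k\ge1}\ve^k\vp_k,\qquad\chi=\sum_{k\ge1}\ve^k\chi_k,\qquad K_i=\sum_{k\ge0}\ve^kK_{i,k},\qquad\Gamma_i=\sum_{k\ge0}\ve^k\Gamma_{i,k},
\]
for which $E_1=E_2=0$. The functions $\vp_k,\chi_k$ are odd in $x$, $\vp_1=\sum\rho_iw_i\sin\theta_i$, and $\vp_k\perp\ker\mathcal L$ for $k\ge2$.

On an interval of $\sigma$ where $h_0$ is constant and $\gamma_2=\gamma_3=0$, the coefficients do not depend on $\sigma$, $\vp$ is odd in $\theta$, and $\Gamma_i=0$. If, on such an interval, $\rho_j=0$ for all $j\ne i$, then $\vp_k$ and $\chi_k$ are trigonometric polynomials in $(m_ix,\theta_i)$.
\end{lem}

\begin{proof}
The coefficient of $\ve^k$ in $E_2$ is $(\partial_x^2+(\partial_y^0)^2)\chi_k+\partial_t\vp_k$ plus terms involving only earlier profiles. The operator acting on $\chi_k$ is invertible on functions odd in $x$. So $E_2$ determines $\chi_k$ once $E_1$ has been solved at order $k$.

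We have $\mathcal L\vp_1=0$. For $k\ge2$ the coefficient of $\ve^k$ in $E_1$ is
\begin{equation}\label{order-k}
\mathcal L\vp_k-2h_0\sum_im_i^2\kappa_i\rho_iw_i\big(\Gamma_{i,k-3}\cos\theta_i-K_{i,k-3}\sin\theta_i\big)+Q_k .
\end{equation}
Here $Q_k\in\mathcal P$ is odd in $x$ and is known from the previous orders, and the sum is absent for $k=2$. By Lemma \ref{le-symbol}, $\ker\mathcal L$ is spanned by the functions $w_ie^{\pm i\theta_i}$.

Every frequency $l$ in $\vp_1$ and $h_1$ has odd $l_1+l_2+l_3$. Every frequency in $Q_2$ therefore has an even sum. Thus $Q_2\perp\ker\mathcal L$, and we can solve for $\vp_2$.

For $k\ge3$ we cancel the kernel component of $Q_k$ by the choice of $\Gamma_{i,k-3}$ and $K_{i,k-3}$, and the rest by the choice of $\vp_k$. To stay in $\mathcal P$, we must check that the coefficients of $w_ie^{\pm i\theta_i}$ in $Q_k$ are divisible by $\rho_i$. On each of the following faces, $\vp_1$ and $h$ are invariant under the indicated shift of $\theta$:
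\[
\begin{array}{c|cccc}
\text{face}&\rho_3=0&\nu=0&\nu=1&r=0\\ \hline
\text{shift}&(0,0,\pi)&(0,\pi,0)&(\pi,0,0)&(\pi,\pi,0)
\end{array}
\]
By \eqref{euler}, the operator \eqref{dy} is tangent to each face. It also commutes with shifts. By induction, all of $\vp_k,\chi_k,Q_k$ have the same invariances. Hence the coefficients in question vanish on $\rho_3=0$ for $i=3$, on $\nu=0$ and $r=0$ for $i=2$, and on $\nu=1$ and $r=0$ for $i=1$. This is the required divisibility. In case (T) only the face $r=0$ is needed.

Suppose now that $h$ is constant on an interval. If $\vp$ is odd in $\theta$, $\chi$ is even in $\theta$, both are independent of $\sigma$, and $\Gamma_i=0$, then $E_1$ is odd and $E_2$ is even in $\theta$. By induction $Q_k$ is odd in $\theta$, and \eqref{order-k} gives $\Gamma_{i,k-3}=0$. The last assertion also follows by induction, because all the operations used preserve trigonometric polynomials in $(m_ix,\theta_i)$.
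\end{proof}

We truncate the four series at an order which tends to infinity sufficiently slowly as $\ve\to0$. The truncated sums have the series as their asymptotic expansions, and they keep the structural properties in Lemma \ref{le-formal}. Their errors are $O(\ve^\infty)$ on the box $0\le r,\rho_3\le3$, $0\le\nu\le1$.

Any solution of \eqref{ode} in this box therefore produces a triple that satisfies \eqref{bounds}. Since $P=\frac h2-h\xi_y+O(\ve^2)$ and the $n_i$ are distinct, its flux is
\begin{equation}\label{flux-rho}
\Pi=h\av{\xi_t\xi_y}+O(\ve^3)=\ve^2\big(\rho_1^2+2\rho_2^2+3\rho_3^2+O(\ve)\big).
\end{equation}
Assume that $\Pi(0)=\ve^2$. By \eqref{flux} and a continuity argument, the solution stays in the box for $0\le y\le\ve^{-3}$, and on this interval
\begin{equation}\label{conserved}
\Pi=\ve^2+O(\ve^\infty),\qquad\rho_1^2+2\rho_2^2+3\rho_3^2=1+O(\ve).
\end{equation}

\subsection{The amplitude equations}

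\begin{lem}\label{le-amp}
If $h_*$ is small enough, the constants $z_2,z_3$ in case {\rm(C)} can be chosen so that
\[
\Gamma_{1,0}=\gamma_3\nu^2\rho_3^2+2\gamma_2\rho_2^2,\qquad
\Gamma_{2,0}=\gamma_3(1-\nu)^2\rho_3^2-\gamma_2\rho_1^2,\qquad
\Gamma_{3,0}=-\gamma_3\nu(1-\nu)\rho_1\rho_2 .
\]
\end{lem}

\begin{proof}
The term $Q_3$ can be computed with $\mu=0$ and $\partial_y=\partial_y^0$. In this setting let $\av{\cdot}$ be the average over $(x,\theta)$. Then $E_1$ is minus the $L^2$ gradient of the action
\begin{align*}
\mathcal A(\vp)&=\av{\tfrac12Y\vp_t^2-\frac{h(1+\xi_x^2)}{2Y}}\\
&=-\tfrac12h_0-\tfrac12\av{\vp\,(\mathcal L+\ve\mathcal L_1)\vp}+\mathcal A_3(\vp)+\ve\mathcal A_3'(\vp)+O(\vp^4),
\end{align*}
where $\mathcal L_1=\partial_x^2(h_1\partial_x^2+\partial_yh_1\partial_y)$ as an operator, and
\[
\mathcal A_3=\tfrac12\av{\vp_t^2\xi_y+h_0(\xi_x^2\xi_y+\xi_y^3)},\qquad
\mathcal A_3'=\tfrac12\av{h_1(\xi_x^2\xi_y+\xi_y^3)}.
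\]

\emph{Step 1: the reduced action.} Keep $h_1$ fixed and replace $\vp_1$ by $\sum\rho_iw_i\sin(\theta_i+\alpha_i)$, with $\alpha\in\T^3$. The corresponding second profile is
\[
\vp_2=\vp_2'+\vp_2'',\qquad\vp_2'=-\mathcal L^{-1}\mathcal L_1\vp_1,\qquad\vp_2''=\mathcal L^{-1}\nabla\mathcal A_3(\vp_1).
\]
Let $S(\alpha)$ be the coefficient of $\ve^4$ in $\mathcal A(\ve\vp_1+\ve^2\vp_2)$. For $\alpha=0$ this function has $E_1=\ve^3Q_3+O(\ve^4)$. Hence $\partial_{\alpha_i}S(0)=-\av{Q_3\,\rho_iw_i\cos\theta_i}$. Pairing \eqref{order-k} with $\rho_iw_i\cos\theta_i$ and using $\av{w_i^2}=2/(m_i^2h_0\kappa_i)$, we find
\begin{equation}\label{gradient}
2\rho_i^2\Gamma_{i,0}=-\partial_{\alpha_i}S(0).
\end{equation}

The function $S$ is quartic in $(\vp_1,h_1)$ and at least quadratic in $\vp_1$. In a term without $h_1$ the four wave phases cancel in pairs. In a term with two factors $h_1$ the two waves have opposite time frequencies, hence opposite phases. Neither kind depends on $\alpha$. Among the terms linear in $h_1$, the two that contain $\vp_2''$ cancel, and what remains is
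\begin{equation}\label{S1}
\mathcal A_3'(\vp_1)+\av{\nabla\mathcal A_3(\vp_1)\,\vp_2'}.
\end{equation}
Here the three wave frequencies must add up to $\pm\ell_2$ or $\pm\ell_3$. Thus
\[
S(\alpha)=S_0+A_2\rho_1^2\rho_2\re\big(z_2C_2e^{-i\ell_2\cdot\alpha}\big)+A_3\rho_1\rho_2\rho_3\re\big(z_3C_3e^{-i\ell_3\cdot\alpha}\big),
\]
where $S_0$ is independent of $\alpha$ and $C_2,C_3$ depend only on $h_0$. If $C_j\ne0$ we take $z_j=2i/C_j$. The real parts then become $2\sin(\ell_j\cdot\alpha)$, and \eqref{gradient} gives the stated formulas.

\emph{Step 2: the constants $C_j$ do not vanish.} Expand $\partial_x\vp_1$ into exponentials, written in the physical variables as $e^{i(px+\omega t+ky)}$. Up to complex conjugation, the triples $(p_j,\omega_j,k_j)_{j=1,2,3}$ that contribute to \eqref{S1} are
\[
\ell_2:\ (1,1,\kappa_1),\ (1,1,\kappa_1),\ (-2,-2,-\kappa_2);\qquad
\ell_3:\ (-1,1,\kappa_1),\ (2,2,\kappa_2),\ (-1,-3,-\kappa_3),
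\]
and their images under $p\mapsto-p$. A triple and its image have equal coefficients, because $w_i'$ is a cosine.

Put $k_0=k_1+k_2+k_3$ and $s_j=\omega_j/(p_j\sqrt{h_0})$, so that $s_j^2=k_j^2+p_j^2$. The relevant component of $h_1$ is a multiple of $h_0e^{-ik_0y}$. For this component, the operator $-\mathcal L^{-1}\mathcal L_1$ replaces $k_j$ by $k_j-k_0$ and multiplies the $j$-th exponential by
\[
\beta_j=\frac{k_j(k_j-k_0)+p_j^2}{k_j^2-(k_j-k_0)^2}.
\]
The trilinear coefficient of $\mathcal A_3$ on three exponentials is $ih_0\mathcal T(k)$, where
\[
\mathcal T(k)=\sum_{\rm cyclic}(s_1s_2-p_1p_2)k_3-3k_1k_2k_3 .
\]
Hence each of $C_2,C_3$ is a nonzero multiple of the corresponding number
\[
C=-\sum_{\rm cyclic}p_1p_2k_3-3k_1k_2k_3+\sum_{j=1}^3\beta_j\,\mathcal T(k-k_0\be_j),
\]
which is unchanged under $p\mapsto-p$. As $h_0\to0$ we have the following limits:
\[
\renewcommand{\arraystretch}{1.3}
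\begin{array}{c|c|c|c|c|c}
&\sqrt{h_0}\,s&\sqrt{h_0}\,k&\beta&h_0^{3/2}\,\mathcal T(k-k_0\be_j)&h_0^{3/2}C\\ \hline
\ell_2&(1,1,1)&(1,1,-1)&(0,0,-\frac23)&(0,0,6)&3-4=-1\\
\ell_3&(-1,1,3)&(1,1,-3)&(-\frac23,-\frac23,\frac65)&(24,18,8)&9-28+\frac{48}5=-\frac{47}5
\end{array}
\]
Both limits in the last column are nonzero, which proves the lemma.
\end{proof}

\subsection{Periodic waves}

Fix a constant $h\in(0,\frac14)$, let $\kappa=(1/h-1)^{1/2}$, and let $\mu=O(\ve^3)$. A \emph{periodic wave} is a family of triples
\[
(\vp,\chi)=(\Phi,X)(x,t+Ky)
\]
with errors $O(\ve^\infty)$, such that $\Phi(x,\theta)$ is odd in $\theta$ and
\[
\Phi=A\sin x\sin\theta+O(\ve^2),\qquad X=O(\ve),\qquad K=\kappa+O(\ve).
\]
Here $A$ is the exact Fourier coefficient of $\Phi$, and we require $A/\ve$ to lie between two positive constants. The next lemma allows us to join different pieces.

\begin{lem}\label{le-unique}
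Suppose that two periodic waves have the same $h$ and $\mu$, and that their fluxes differ by $O(\ve^\infty)$. Then their data $(\Phi,X,K)$ differ by $O(\ve^\infty)$.
\end{lem}

\begin{proof}
We mark the differences of the data by a dot and set $N_k=\|\dot\Phi\|_{H^k}+\|\dot X\|_{H^k}+\ve|\dot K|$. Subtracting the two values of $E_1$, of $E_2$ and of $\Pi$, we obtain, up to $O(\ve^\infty)$ and for $k\ge2$,
\begin{align*}
\big\|\mathcal L\dot\Phi+2h\kappa A\dot K\sin x\sin\theta\big\|_{H^k}&\lesssim\ve N_{k+4},\\
\big\|(\partial_x^2+\kappa^2\partial_\theta^2)\dot X+\partial_\theta\dot\Phi\big\|_{H^k}&\lesssim\ve N_{k+4}+\ve|\dot K|,\\
\ve|\dot A|&\lesssim\ve^2N_{k+4}+\ve^2|\dot K| .
\end{align*}
In the last line we used that the quadratic part of $-\av{\xi_tP}$ is $hK\av{\Phi_{x\theta}^2}$.

By Lemma \ref{le-symbol}(i), the first line controls $\ve|\dot K|$ and the part of $\dot\Phi$ orthogonal to $\sin x\sin\theta$. The third line then controls $\dot A$, and the second controls $\dot X$. Altogether $N_k\lesssim\ve N_{k+5}+O(\ve^\infty)$. Every $N_k$ is bounded, so iteration gives $N_k=O(\ve^\infty)$.
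\end{proof}

We now define $\mathcal W_{\ve,\mu}$. Take case (T) with $h_0\equiv h_*$. Then $\Gamma_1=0$, so $\rho_1$ is constant. By \eqref{flux-rho} and the intermediate value theorem we can choose $\rho_1$ so that $\Pi=\ve^2$. The result is a periodic wave that satisfies \eqref{bounds}.

\subsection{Choice of parameters}

Let $(m,n)=(m_i,n_i)$ with $i\in\{2,3\}$. We use case (C) with $h_0=h_*n^2/m^4$. Put $\Lambda=\ve^{-1/2}$, so that $e^{-\Lambda}=O(\ve^\infty)$, and let $C_0$ be a large constant. Choose $0\le\gamma_3\le1$, supported in $[1,C_0\Lambda+1]$ and equal to $1$ on $[2,C_0\Lambda]$. Set $\gamma_2(\sigma)=\gamma_3(\sigma-C_0\Lambda-1)$.

We solve \eqref{ode} for $0\le\sigma\le2C_0\Lambda+3$ with the initial data
\[
\rho_1=\rho_2=e^{-\Lambda}\quad\text{if }i=3,\qquad\qquad\rho_1=e^{-\Lambda},\ \ \rho_3=0\quad\text{if }i=2 .
\]
The remaining amplitude $\rho_i(0)$ is chosen so that $\Pi(0)=\ve^2$. Then \eqref{conserved} holds, and every nonzero amplitude satisfies $\frac d{d\sigma}\log\rho_j=\Gamma_{j,0}+O(\ve)$.

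\emph{The interval $\sigma\le C_0\Lambda+1$.} Here $\gamma_2=0$. If $i=2$, then $\rho_3\equiv0$, and $\log\rho_1$ and $\log\rho_2$ change only by $O(\ve\Lambda)$. If $i=3$, Lemma \ref{le-amp} gives
\[
\frac d{d\sigma}\log\frac{\rho_2}{\rho_1}=\gamma_3\rho_3^2(1-2\nu)+O(\ve).
\]
The factor $1-2\nu$ has the sign opposite to that of $\log(\rho_2/\rho_1)$. Hence $|\log(\rho_2/\rho_1)|\lesssim\ve\Lambda$, and $\frac13\le\nu\le\frac23$. By \eqref{conserved} there is an absolute constant $c>0$ with
\[
\frac d{d\sigma}\log\frac{\rho_1}{\rho_3}=\gamma_3\big(\nu^2\rho_3^2+\nu(1-\nu)\rho_1\rho_2\big)+O(\ve)\ge c\gamma_3-O(\ve).
\]
If $C_0$ is large, we reach $\rho_3\lesssim e^{-\Lambda}$ at the end of the interval.

\emph{The interval $\sigma\ge C_0\Lambda+1$.} Here $\gamma_3=0$, so the bound $\rho_3\lesssim e^{-\Lambda}$ persists. In both cases $\log(\rho_2/\rho_1)\le\Lambda+1$ at the start, and
\[
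\frac d{d\sigma}\log\frac{\rho_2}{\rho_1}=-\gamma_2(\rho_1^2+2\rho_2^2)+O(\ve)=-\gamma_2+O(\ve).
\]
For $C_0\ge3$ we therefore have $\nu+\rho_3\lesssim e^{-\Lambda}$ when $\sigma\ge2C_0\Lambda+2$.

\emph{The two ends.} On the first and last unit intervals of $\sigma$ the cutoff functions vanish and the amplitudes are constant. We replace the exponentially small variables by zero. At the first end this variable is $r$ if $i=3$ and $1-\nu$ if $i=2$. At the last end the variables are $\nu$ and $\rho_3$. On bounded intervals of $y$ the triple changes by $O(\ve^\infty)$. By Lemma \ref{le-formal}, \eqref{scaling} and \eqref{conserved}, we obtain the following, up to translations in $y$.
\begin{itemize}
\item The first end is the image under $\mathcal S_{m,n}$ of a periodic wave with $h=h_*$, parameter $\mu/m^2$ and flux $(\ve')^2+O(\ve^\infty)$.
\item The last end is a periodic wave with $h=h_0$, parameter $\mu$ and flux $\ve^2+O(\ve^\infty)$.
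\end{itemize}

Next take case (T) on $0\le\sigma\le3$ with $\Pi(0)=\ve^2$. Let $h$ equal $h_*n^2/m^4$ for $\sigma\le1$ and $h_*$ for $\sigma\ge2$. Both ends of this taper are periodic waves with flux $\ve^2+O(\ve^\infty)$.

Finally we place, in the order of increasing $y$, the wave $\mathcal S_{m,n}\mathcal W_{\ve',\mu/m^2}$, the converter, the taper and the wave $\mathcal W_{\ve,\mu}$. Consecutive pieces overlap on an interval where both have the same constant $h$, and a bounded translation in $y$ aligns their phases. By Lemma \ref{le-unique} they then differ by $O(\ve^\infty)$ on a unit interval. We join them there with a fixed cutoff function, which preserves \eqref{bounds}. The total length is $O(\ve^{-2}\Lambda)\le\ve^{-3}$. This proves Proposition \ref{prop-1}. \qed

\section{Proof of the iteration proposition II: reduction of the stress}\label{sec-II}

\subsection{Building blocks}

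Let $\mathcal K=\{a_1\le x_2\le a_2\}\subset\mathcal U$ be a closed slab. Fix $k\in\R^3\setminus\{0\}$ and $\omega\in\R$. A \emph{profile} is a smooth function $H(\bx,t,\theta)$ which is $2\pi$-periodic in $\theta$. It may also depend smoothly on $\la^{-1}\in[0,1]$. For a positive integer $\la$ we write
\[
H^\la(\bx,t)=H\big(\bx,t,\la(k\cdot\bx+\omega t)\big).
\]
We always assume that either $k=\be_1$ or the spatial support of $H$ lies in a small cube, so that $H^\la$ is defined on the torus. The operator $\partial_\theta^{-1}$ is the primitive with zero mean.

\begin{lem}\label{le-wave}
Let $(u,B)$ be a smooth divergence-free solution of \eqref{ind} in $\mathcal U\times[0,T]$. Let $w$ be a vector profile and $S$ a symmetric tensor profile, independent of $\la$ and with zero mean in $\theta$. Assume that they are supported in $\mathcal K$, that $k\cdot B\neq0$ on their support, and that
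\[
k\cdot w=0,\qquad\omega w+Sk=0 .
\]
Then there are a smooth divergence-free solution $(\tilde u,\tilde B)$ of \eqref{ind}, equal to $(u,B)$ outside $\mathcal K$, and a smooth symmetric tensor $\tilde S$ supported in $\mathcal K$, such that $\partial_t(\tilde u-u)+\div\tilde S=0$ and
\[
\|\tilde u-u-w^\la\|_0+\|\tilde J-J-w^\la\|_0+\|\tilde B-B\|_0+\|\tilde S-S^\la\|_0\lesssim\la^{-1}.
\]
\end{lem}

\begin{proof}
Define
\[
Z=-\frac{\partial_\theta^{-3}w}{|k|^2\,k\cdot B},\qquad\Xi=k\times\partial_\theta Z,\qquad\Theta=\la^{-3}\curl(Z^\la)=\la^{-2}\big(\Xi+\la^{-1}\curl_\bx Z\big)^\la .
\]
For each $t$ let $X_s$ be the flow of $-\Theta(\cdot,t)$, and put $X=X_1$. These maps preserve volume and equal the identity outside $\mathcal K$.

Let $u_e=u-J$ be the electron velocity. Equation \eqref{ind} says that the space-time vector fields $\partial_t+u_e\cdot\nabla$ and $B\cdot\nabla$ commute. We pull both back by $(\bx,t)\mapsto(X(\bx,t),t)$ and obtain the divergence-free fields
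\[
\tilde B=(\nabla X)^{-1}B\circ X,\qquad\tilde u_e=(\nabla X)^{-1}(u_e\circ X-\partial_tX).
\]
Pullback preserves commutators, so $\tilde B$ and $\tilde u:=\tilde u_e+\curl\tilde B$ solve \eqref{ind}. The velocity $u_e^s$ obtained in the same way from $X_s$ satisfies $\partial_su_e^s=\partial_t\Theta+\curl(\Theta\times u_e^s)$. The right side is a curl, so $\tilde u-u$ has zero spatial mean.

We have $X_s=\bx+\la^{-2}H_s^\la$, where $H_0=0$ and
\[
\partial_sH_s=-\big(\Xi+\la^{-1}\curl_\bx Z\big)\big(\bx+\la^{-2}H_s,\ t,\ \theta+\la^{-1}k\cdot H_s\big).
\]
By smooth dependence on parameters, $H_1$ is a profile, and it equals $-\Xi$ at $\la^{-1}=0$. It follows that
\[
\tilde B-B=\la^{-1}\big((k\cdot B)\partial_\theta\Xi+\la^{-1}H'\big)^\la,\qquad\tilde u_e-u_e=\la^{-1}(H'')^\la
\]
for some profiles $H'$ and $H''$. Since $(k\cdot B)\,k\times\partial_\theta^2\Xi=w$, both $\tilde J-J$ and $\tilde u-u$ equal $w^\la$ up to $\la^{-1}$ times a profile. Write $\tilde u-u=(w+\la^{-1}w_1)^\la$.

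It remains to find $\tilde S$. Because $\omega w+Sk=0$,
\[
\mathcal F:=\partial_t(\tilde u-u)+\div(S^\la)=\big(\partial_tw+\div_\bx S+\omega\partial_\theta w_1\big)^\la+\la^{-1}(\partial_tw_1)^\la .
\]
The first profile on the right has zero mean in $\theta$. For any vector profile $H$ with zero mean we can choose a symmetric profile $\Sigma$, linear in $\partial_\theta^{-1}H$, such that $\Sigma k=\partial_\theta^{-1}H$. Then
\[
H^\la=\la^{-1}\div(\Sigma^\la)-\la^{-1}(\div_\bx\Sigma)^\la .
\]
We apply this identity twice to the first profile and once to the oscillating part of the second. We get $\mathcal F=\div S'+\mathcal F'$, where $S'$ and $\mathcal F'$ are supported in $\mathcal K$ and $\|S'\|_0+\|\mathcal F'\|_{C_tC^1_x}\lesssim\la^{-1}$. Like $\mathcal F$, the field $\mathcal F'$ has zero spatial mean. By Lemma \ref{le-div} we can take $\tilde S=S^\la-S'-\mathcal R\mathcal F'$.
\end{proof}

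\subsection{Cutoff functions}

Let $(u,B,R)$ and $\delta$ be given. Since $R$ is continuous and vanishes on $\partial\mathcal U$, there is $\zeta=\zeta(x_2)\in C_c^\infty(0,a)$ with $0\le\zeta<1$ and $\|(1-\zeta^2)R\|_0\le\delta/2$. Fix a closed slab $\mathcal K\subset\mathcal U$ whose interior contains the support of $\zeta$. The tensor $(1-\zeta^2)R$ is uniformly positive definite on $\mathcal K\times[0,T]$.

Let $\eta>0$ be small. In the rest of this section $O(\eta)$ refers to the supremum norm, with a constant that depends only on $u,B,R,\zeta$ and $\mathcal K$.

Take a smooth partition of unity $\sum\phi_\alpha^2=1$ subordinate to small space-time cubes, which fall into $16$ families of pairwise disjoint cubes. In each cube that meets the support of $\zeta$ and the time interval, pick a point $z_\alpha$ and diagonalize $\zeta^2R(z_\alpha)$. Turn each eigenvector by an angle at most $\eta$, so that it makes an angle at least $\eta$ with the line $\R B(z_\alpha)$.

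Let the index $j$ run over the pairs formed by a cube and an eigenvector. Denote by $d_j$ the turned unit vector, and by $a_j$ the product of $\phi_\alpha$ with the square root of the eigenvalue. Let $k_j$ be the component of $B(z_\alpha)$ orthogonal to $d_j$, and put $u_j=u(z_\alpha)$. If the cubes are small enough, they lie in $\mathcal K$ and
\begin{equation}\label{decomp}
\sum_ja_j^2\,d_j\otimes d_j=\zeta^2R+O(\eta),\qquad k_j\cdot B>0\ \text{ and }\ |u-u_j|\le\eta\ \text{ on }\operatorname{supp}a_j .
\end{equation}

The indices $j$ fall into $48$ families, in each of which the $a_j$ have disjoint supports. Fix $48$ smooth functions on $\T$ with disjoint supports and mean square $1$. These are the temporal pulses. Let $g_j$ be the pulse assigned to the family of $j$.

\subsection{Perturbations of the velocity and magnetic fields}

We first add the temporal corrector. To keep it supported in $\mathcal K$, we let the pulses travel in the direction $x_1$ at the high speed $\eta^{-1}$. Put
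\[
Q=\sum_ja_j^2\big(g_j(\theta)^2-1\big)d_j\otimes d_j,\qquad S_0=Q-Q_{11}\Id,\qquad w_0=-\eta\,S_0\be_1 .
\]
Since $B_1>0$, Lemma \ref{le-wave} applies to $(w_0,S_0)$ with $k=\be_1$, $\omega=\eta^{-1}$ and a large frequency $\la_0$. Note that $w_0=O(\eta)$. From now on $Q$ and $g_j$ are evaluated at $\theta=\la_0(x_1+t/\eta)$.

Next we add the principal perturbations, one index $j$ at a time. We apply Lemma \ref{le-wave} with $k=k_j$, $\omega=-k_j\cdot u_j$, a large frequency $\la_j$, and the profiles
\[
w_j=\sqrt2\,a_jg_j\,d_j\cos\theta,\qquad
S_j=u_j\otimes w_j+w_j\otimes u_j+a_j^2g_j^2\cos(2\theta)\,d_j\otimes d_j .
\]
Each step changes the magnetic field as little as we wish, so the conditions $k_j\cdot B>0$ and $B_1>0$ persist. Denote the final fields by $(\tilde u,\tilde B)$, and the sum of all tensors produced by the lemma by $\tilde S$.

Set $W=\sum_jw_j^{\la_j}$. The summands have disjoint supports, so $\|W\|_0\le C\|R\|_0^{1/2}$ with an absolute constant $C$. If the frequencies are chosen successively large enough, then
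\begin{equation}\label{increments}
\tilde u-u=W+O(\eta),\qquad\tilde J-J=W+O(\eta),\qquad\tilde B-B=O(\eta).
\end{equation}

\subsection{New stress tensor}

Since $\partial_t(\tilde u-u)+\div\tilde S=0$, the new fields solve \eqref{sub}, with a new pressure, for the stress
\[
R'=R+\tilde S+Q_{11}\Id-(\tilde u\otimes\tilde u-u\otimes u)+(\tilde B\otimes\tilde B-B\otimes B).
\]
The disjointness of the supports gives
\[
Q+\sum_jS_j^{\la_j}=W\otimes W+\sum_j\big(u_j\otimes w_j^{\la_j}+w_j^{\la_j}\otimes u_j\big)-\sum_ja_j^2\,d_j\otimes d_j .
\]
By \eqref{decomp} and \eqref{increments} we conclude that
\[
R'=(1-\zeta^2)R+O(\eta),
\]
where the error is smooth and supported in $\mathcal K$.

The resulting change of the integral in \eqref{iter-2} is a smooth function of time, equal to
\[
e(t)=\int_{\T^3}\Big(2u\cdot W+|W|^2-\sum_ja_j^2\Big)\,d\bx+O(\eta).
\]
The integrand is a sum of terms which oscillate in space, with zero mean, at the frequencies $\la_0$ and $\la_j$. For successively large frequencies we thus have $e(t)=O(\eta)$, uniformly in $t$. Fix a smooth function $\phi$ supported in $\mathcal K$ with integral $\frac13$, and define
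\[
\tilde R=R'-e(t)\phi\,\Id .
\]
This changes only the pressure in \eqref{sub}, and it makes \eqref{iter-2} exact.

We finally choose $\eta$ so small that $\tilde R$ is positive definite on $\mathcal K$, that $\|\tilde R\|_0\le\delta$, and that the errors in \eqref{increments} are at most $\|R\|_0^{1/2}$. Then \eqref{iter-1} holds with an absolute constant $M$. This proves Proposition \ref{prop-2}. \qed

\appendix

\section{Technical lemmas}

\begin{lem}\label{le-flux}
Every triple satisfies \eqref{flux}.
\end{lem}

\begin{proof}
Write $s=\vp_t$, so that $s_x=\xi_t$. Since $\partial_t(YP)=h\xi_x\xi_{xt}/Y-P\xi_{yt}$, the last two terms of $E_1$ contribute $\partial_y\av{\xi_tP}$ to $\av{sE_1}$.

The first two terms of $E_1$ are $\mathcal Mb$, where $\mathcal M=Y\partial_t-s_y\partial_x$. This operator is skew-adjoint for $\av{\cdot}$, because $Y_t=s_{xy}$. Hence
\[
\av{s\,\mathcal Mb}=\mu\av{\chi\,\mathcal Ms}=\mu\av{Y\chi D_ts}.
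\]
Now $s=\mu\chi-\Delta\chi+E_2$, and
\[
\chi D_t(\mu\chi-\Delta\chi)=\tfrac12D_t\Big(\mu\chi^2+\sum_k(D_k\chi)^2\Big)-\sum_kD_k(\chi D_kD_t\chi).
\]
For any periodic $H$ we have $\av{YD_tH}=-\partial_y\av{\xi_tH}$, $\av{YD_1H}=-\partial_y\av{\xi_xH}$ and $\av{YD_2H}=\partial_y\av H$. These identities give \eqref{flux}.
\end{proof}

\begin{lem}\label{le-div}
Let $H$ be a smooth vector field on $\T^3$ with zero mean, supported in $\{a_1\le x_2\le a_2\}$, where $0\le a_1<a_2\le\pi$. There is a smooth symmetric tensor $\mathcal RH$, linear in $H$ and supported in the same slab, such that $\div\mathcal RH=H$ and $\|\mathcal RH\|_0\lesssim\|H\|_{C^1}$.
\end{lem}

\begin{proof}
Let $\bar H(x_2)$ be the average of $H$ over $(x_1,x_3)$. Put $I=\int_0^{x_2}\bar H$, $Z=(\partial_1^2+\partial_3^2)^{-1}(H-\bar H)$ and $\nabla'=(\partial_1,0,\partial_3)$. Then
\[
\mathcal RH=I\otimes\be_2+\be_2\otimes I-I_2\,\be_2\otimes\be_2+\nabla'Z+(\nabla'Z)^T-(\div Z)(\Id-\be_2\otimes\be_2)
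\]
has the required properties.
\end{proof}

For completeness we include the conservation statement in our class of solutions. The argument is that of \cite{CET,DS}.

\begin{lem}\label{le-cons}
Let $u,B$ be bounded and divergence-free, with $J\in L^1_{t,x}$, and let \eqref{ind} hold. If $B\in L^3_tB^s_{3,\infty}$ for some $s>\frac23$, then $\mathcal D=0$.
\end{lem}

\begin{proof}
We may assume $s<1$. Let $E=(J-u)\times B$, and let the subscript $\ell$ denote spatial mollification at the scale $\ell$. Then
\[
\partial_t\tfrac12|B_\ell|^2+\div(E_\ell\times B_\ell)-(u\times B)_\ell\cdot J_\ell=-\big((J\times B)_\ell-J_\ell\times B_\ell\big)\cdot J_\ell .
\]
The left side converges in distributions to $-\mathcal D$. The bracket on the right equals $\div(\Sigma-\frac12\tr\Sigma\,\Id)$, where $\Sigma=(B\otimes B)_\ell-B_\ell\otimes B_\ell$. Tested against $\zeta$, the right side is therefore bounded by
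\[
C\|\Sigma\|_{L^{3/2}_{t,x}}\|\nabla(\zeta J_\ell)\|_{L^3_{t,x}}\lesssim\ell^{2s}\,\ell^{s-2},
\]
which tends to zero.
\end{proof}

\end{document}
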